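# The Wiener criterion for large solutions of quasilinear elliptic equations with absorption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the bounded open sets on which $\operatorname{div}A(x,\nabla u)=g(u)$ has a solution that blows up at the whole boundary. We also characterize the removable compact sets of this equation. The operator is of $p$-Laplace type with measurable coefficients, $1<p<N$. The nonlinearities include all powers $u^q$ with $q>p-1$ and the exponential. This extends the theorems of Labutin and of Baras and Pierre for $\Delta u=u^q$, and it closes the gaps left by Nguyen–Véron and Bidaut-Véron.

## 1. Introduction

Let $1<p<N$. Let $A:\mathbb R^N\times\mathbb R^N\to\mathbb R^N$ be a Carathéodory map satisfying the usual conditions of [HKM]:
$$A(x,\xi)\cdot\xi\ge\alpha|\xi|^p,\qquad |A(x,\xi)|\le\beta|\xi|^{p-1},\qquad A(x,\lambda\xi)=\lambda|\lambda|^{p-2}A(x,\xi)\quad(\lambda\neq0),$$
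with $\alpha,\beta>0$, and $(A(x,\xi)-A(x,\xi'))\cdot(\xi-\xi')>0$ for $\xi\ne\xi'$. We study
$$\mathcal Lu:=\operatorname{div}A(x,\nabla u)=g(u).\tag{1.1}$$
Solutions and subsolutions ($\mathcal Lu\ge g(u)$) are continuous $W^{1,p}_{loc}$ functions, and the equation is understood weakly. A solution in a bounded open set $\Omega$ is *large* if $u(x)\to+\infty$ as $x\to\partial\Omega$.

The function $g:\mathbb R\to\mathbb R$ is continuous and nondecreasing. We assume that for some $t_0\ge1$, $q>p-1$ and $C_0\ge1$:

* **(G1)** $g(t)/t^q$ is positive and nondecreasing on $[t_0,\infty)$;
* **(G2)** $g(2t)/g(t)\le C_0\,g(2\tau)/g(\tau)$ whenever $t_0\le t\le\tau$.

Condition (G2) is automatic if $g(2t)\le Cg(t)$ for $t\ge t_0$. Both conditions hold if, for large $t$, $g(t)$ equals $t^a\log^bt$ with $a>p-1$, or $e^t-1$, or $\exp(t^b)$ with $b>0$, or $\exp(e^t)$.

### Known results

Write $C_{a,s}$ for Bessel capacity and $\hat q=q/(q-p+1)$.

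*Large solutions.* For $\Delta u=u^q$, the sets that carry a large solution were characterized by Dhersin and Le Gall [DL] for $q=2$ and by Labutin [L] for all $q>1$. The answer is a Wiener test with the capacity $C_{2,q'}$. Marcus and Véron [MV] proved the pointwise version.

For the $p$-Laplacian, the best results I know are the sufficient conditions of Nguyen and Véron [NV].

* For $\Delta_pu=u^q$, they require a Wiener test with $C_{p,\,q_1/(q_1-p+1)}$ for some $q_1>\max\{Nq/p,\ N(p-1)/(N-p)\}$. They point out that this is not optimal for $p=2$.
* For $\Delta_pu=e^u-1$, they require a Wiener test with the $(N-p)$-dimensional Hausdorff content.

*Removable sets.* Baras and Pierre [BP] proved that a compact set $K$ is removable for $\Delta u=|u|^{q-1}u$ if and only if $C_{2,q'}(K)=0$. For $p\ne2$, Bidaut-Véron [B] proved removability when $C_{1,R}(K)=0$ for some $R>p\hat q$. The existence theorem of [BNV] for measure data points to $C_{p,\hat q}$ as the right capacity. Phuc and Verbitsky [PV] obtained this endpoint for the equation with the opposite sign, $-\Delta_pu=u^q$. For $\Delta u=e^u-1$, Véron [V] proved interior removability in the class of $\sigma$-moderate solutions under an Orlicz capacity condition.

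### New results

All measures are finite and nonnegative, and $\|\mu\|$ is the total mass. Define the Wolff potentials
$$W_\rho\mu(x)=\int_\rho^\infty\Big(\frac{\mu(B(x,s))}{s^{N-p}}\Big)^{\frac1{p-1}}\frac{ds}s,\qquad W\mu=W_0\mu .$$
Put $\tilde g=g\,1_{(t_0,\infty)}$. Call $\mu$ *admissible* if $\int_{\mathbb R^N}\tilde g(W\mu)\,dx\le\|\mu\|$. For compact $K$, set
$$\operatorname{Cap}_g(K)=\sup\{\|\mu\|:\ \mu\text{ admissible},\ \operatorname{supp}\mu\subset K\}.$$
This capacity does not depend on $A$.

**Theorem 1.** *Let $\Omega$ be bounded and open. Then (1.1) has a maximal solution $U$ in $\Omega$. For $x_0\in\partial\Omega$, we have $U(x)\to\infty$ as $x\to x_0$ if and only if*
$$\int_0^1\Big(\frac{\operatorname{Cap}_g(\overline B(x_0,r)\setminus\Omega)}{r^{N-p}}\Big)^{\frac1{p-1}}\frac{dr}r=\infty.\tag{1.2}$$
*In particular, a large solution exists if and only if (1.2) holds at every $x_0\in\partial\Omega$.*

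Call a compact set $K$ *removable* if, for every open $G\supset K$, every solution in $G\setminus K$ that is bounded below near $K$ extends to a solution in $G$.

**Theorem 2.** *$K$ is removable if and only if $\operatorname{Cap}_g(K)=0$. If $g$ is odd, the lower bound can be dropped from the definition.*

**Theorem 3.** *Let $K$ be a compact subset of a closed unit ball.*

*(a) If $g(t)=|t|^{q-1}t$ and $t_0=1$, then $\operatorname{Cap}_g(K)\asymp C_{p,\hat q}(K)$. Hence Theorems 1 and 2 hold with the Bessel capacity $C_{p,\,q/(q-p+1)}$.*

*(b) If $g(t)=e^t$ or $e^t-1$, and $t_0=q=p$, then*
$$\operatorname{Cap}_g(K)\asymp\sup\{\|\mu\|:\ \operatorname{supp}\mu\subset K,\ \ W_\rho\mu\le\log(e/\rho)\text{ on }\mathbb R^N\text{ for all }0<\rho\le1\}.$$

To my knowledge, Theorem 1 is new for $\Delta_pu=u^q$ with $p\neq2$, and also for $\Delta u=e^u$. Section 7 shows that the Hausdorff condition of [NV] is not necessary.

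### Method

The starting point is Kon'kov's proof of Keller–Osserman estimates for operators with measurable coefficients [K]. He uses no radial barriers. He estimates the increment of $\sup_{|x|=r}u$ across one layer, and then sums over geometric sequences of levels and radii. A layer of width $\rho$ at level $t$ is measured by the number $\rho^pg(t)/t^{p-1}$.

We replace his spheres by the level sets of a nonlinear potential $v$ and use the sum
$$\sum_k\frac{g(t_k)}{t_k^{p-1}}\operatorname{dist}\big(x,\{v\le t_k\}\big)^p,\qquad t_k=2^kt_0,$$
as a cutoff around the singular set. A fixed point argument produces $v$ (Section 3). The cutoff gives an estimate on one scale (Section 4), which takes the place of the double integration by parts available for the Laplacian. Both directions of Theorem 1 then follow by summing over scales.

## 2. Preliminaries

Constants $c,C$ depend only on $N,p,\alpha,\beta,g,t_0,q,C_0$ unless stated otherwise. Put
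$$d=\frac{N-p}{p-1},\quad \kappa=\frac N{N-p},\quad p'=\frac p{p-1},\quad t_k=2^kt_0,\quad g_k=g(t_k),\quad h_k=\frac{g_k}{t_k^{p-1}}\quad(k\ge0).$$
By (G1),
$$h_{k+1}\ge2^{q-p+1}h_k,\qquad \tilde g(\theta t)\le\theta^q\tilde g(t)\quad(0<\theta\le1).\tag{2.1}$$
Hence $\theta\mu$ is admissible whenever $\mu$ is. Moreover $\operatorname{Cap}_g(K)<\infty$, because $W\mu\ge c_K\|\mu\|^{1/(p-1)}$ on a ball containing $K$ and $q>p-1$.

Let $D^{1,p}$ be the completion of $C_c^\infty(\mathbb R^N)$ in the norm $\|\nabla\varphi\|_p$. Let $\operatorname{cap}E$ be the infimum of $\int|\nabla\varphi|^p$ over $\varphi\in D^{1,p}$ with $\varphi\ge1$ near $E$. Sobolev's inequality gives $|E|^{1/\kappa}\le C\operatorname{cap}E$.

### Standard facts

We use the following results; see [HKM], [MZ].

**(F1)** Let $f$ be continuous and nondecreasing, and let $\phi$ be bounded. The equation $-\mathcal Ly+f(y)=\phi$ obeys the comparison principle. On a smooth bounded open set, it has a solution with any constant boundary value, continuous up to the boundary. A locally bounded sequence of solutions has a subsequence that converges locally uniformly to a solution, with weak convergence of $A(x,\nabla y)$ in $L^{p'}_{loc}$.

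**(F2)** A compactly supported measure $\nu\in(D^{1,p})^*$ has a unique *potential* $v\in D^{1,p}$, defined by $-\mathcal Lv=\nu$. It increases with $\nu$. By Kilpeläinen and Malý [KM], its lower semicontinuous representative is $A$-superharmonic and satisfies
$$cW\nu\le v\le CW\nu .$$
It is continuous if $\nu$ has a bounded density. Every compact set $H$ carries a capacitary measure, of mass at most $C\operatorname{cap}H$, whose potential equals $1$ in the interior of $H$.

**(F3)** Let $b\ge0$ be a constant. If $y\in W_0^{1,p}(B_R)$ and $-\mathcal Ly\ge-b$, then $y\ge-C(bR^p)^{1/(p-1)}$. If $y\ge0$ and $-\mathcal Ly\ge-b$ in $B_{2R}$, then for $0<\sigma<N(p-1)/(N-1)$,
$$\Big(R^{-N}\int_{B_R}|\nabla y|^\sigma\Big)^{1/\sigma}\le\frac{C_\sigma}R\Big(\inf_{B_R}y+(bR^p)^{\frac1{p-1}}\Big).$$
This is the gradient form of Trudinger's weak Harnack inequality.

### Wolff potentials

If $|x-y|\le\rho\le s$, then $B(x,s)\subset B(y,2s)$. Therefore
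$$W_\rho\mu(x)\le2^dW_{2\rho}\mu(y)\qquad\text{if }|x-y|\le\rho.\tag{2.2}$$

Let $\mu_\delta$ be the standard mollification of $\mu$ at scale $\delta$. For $s\ge\delta$, we have $\mu(B(x,s))\le\mu_\delta(B(x,2s))$ and $\mu_\delta(B(x,s))\le\mu(B(x,2s))$. For $s<\delta$, we have $\mu_\delta(B(x,s))\le C(s/\delta)^N\mu(B(x,2\delta))$. Hence
$$cW_\delta\mu\le W\mu_\delta\le CW_\delta\mu.\tag{2.3}$$

Splitting the integral at the optimal radius gives Hedberg's inequality $(W\mu)^{p-1}\le C\|\mu\|^{p/N}(\mathcal M\mu)^{1/\kappa}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. Hence
$$|\{W\mu>t\}|\le C\big(t^{1-p}\|\mu\|\big)^\kappa .\tag{2.4}$$

## 3. A potential adapted to a compact set

For $\delta>0$, define
$$\Phi(\tau)=\sum_{k\ge0}h_k\min\{1,(2\tau/t_k-1)_+\},\qquad V^\delta_\mu(x)=p\int_\delta^\infty\Phi(W_\rho\mu(x))\,\rho^{p-1}d\rho .$$
Let $R_t(x)=\sup\{\rho>0:W_\rho\mu(x)\ge t\}$, with $\sup\emptyset=0$. Then
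$$\sum_kh_k(R_{t_k}^p-\delta^p)_+\le V_\mu^\delta\le\sum_kh_k(R_{t_k/2}^p-\delta^p)_+.\tag{3.1}$$
Put $L_1=2^{d+1}$.

**Lemma 4.** *(a) For all $\mu$ and $\delta>0$,*
$$\sum_kg_k\,|\{W_\delta\mu>L_1t_k\}|\le C\int V_\mu^\delta\,d\mu .$$
*(b) If $\sum_kg_k|\{W\mu>L_1t_k\}|\le C'\|\mu\|$, then $c'\mu$ is admissible for some $c'>0$ that depends only on $C'$ and the data.*

*Proof.* (a) Suppose $W_\delta\mu(x)>L_1t$. Choose $\rho>\delta$ with $W_\rho\mu(x)=2^dt$. By (2.2), $R_t(y)\ge2\rho$ for all $y\in B(x,\rho)$.

Put $I=\int_{B(x,\rho)}|x-y|^{p-1-N}d\mu(y)$. For $s\le\rho$, we have $\mu(B(x,s))\le s^{N-p+1}I$. Hence
$$t\le W_\delta\mu(x)-W_\rho\mu(x)\le(p-1)(\rho I)^{1/(p-1)}.$$
It follows that
$$t^{p-1}\le C\int_{\{R_t>2\delta\}}R_t(y)\,|x-y|^{p-1-N}\,1_{\{|x-y|<R_t(y)\}}\,d\mu(y).$$
Integration in $x$ gives
$$t^{p-1}|\{W_\delta\mu>L_1t\}|\le C\int_{\{R_t>2\delta\}}R_t^p\,d\mu\le C\int(R_t^p-\delta^p)_+\,d\mu.$$
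Take $t=t_k$, multiply by $h_k$, sum over $k$, and use (3.1).

(b) Let $2\theta L_1\le1$. Where $W\mu\le L_1t_0$, we have $\tilde g(\theta W\mu)=0$. Where $L_1t_k<W\mu\le L_1t_{k+1}$, we have $\tilde g(\theta W\mu)\le(2\theta L_1)^qg_k$. Thus
$$\int\tilde g(\theta W\mu)\le C'(2\theta L_1)^q\|\mu\|\le\theta^{p-1}\|\mu\|$$
for small $\theta$. Take $c'=\theta^{p-1}$. ∎

**Lemma 5.** *There are a constant $L$ and an integer $l\ge1$ with the following property. Let $K$ be compact and $a>L\operatorname{Cap}_g(K)$. Then there is $0\le\nu\in C_c^\infty(\mathbb R^N)$ with $\|\nu\|\le Ca$ whose potential $v$ satisfies*
$$\sum_{k\ge0}h_k\rho_k^p\ge2\ \text{ on }K,\qquad\sum_{k\ge l}g_{k-l}|O_k|\le Ca,\tag{3.2}$$
*where $O_k=\{v>t_k\}$ and $\rho_k(x)=\operatorname{dist}(x,\mathbb R^N\setminus O_k)$.*

*Proof.* Let $\mathcal X$ be the set of measures on $K$ of mass at most $a$. It is convex and weak-* compact.

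The map $(x,\mu)\mapsto V^\delta_\mu(x)$ is continuous on $K\times\mathcal X$. Indeed, if $(x_i,\mu_i)\to(x,\mu)$, then $\mu_i(B(x_i,s))\to\mu(B(x,s))$ for all but countably many $s$. Dominated convergence applies twice, since $W_\rho\mu_i\le Ca^{1/(p-1)}\rho^{-d}$ and $\Phi$ is continuous and vanishes near $0$.

Consequently $\Psi(\mu,\mu')=\int(V^\delta_\mu-2)\,d(\mu-\mu')$ is continuous in $\mu$, affine in $\mu'$, and zero on the diagonal. Ky Fan's inequality [F] gives $\mu=\mu^{(\delta)}\in\mathcal X$ with $\Psi(\mu,\mu')\le0$ for all $\mu'\in\mathcal X$. Take $\mu'=0$, and then take $\mu'$ equal to $\mu$ plus a small point mass. This gives
$$\int V_\mu^\delta\,d\mu\le2a,\qquad\text{and}\qquad V_\mu^\delta\ge2\text{ on }K\ \text{ if }\|\mu\|<a.\tag{3.3}$$

Suppose that $\|\mu^{(\delta)}\|=a$ for every $\delta$. Let $\mu^*$ be a weak-* limit along a sequence $\delta_i\to0$. Then $\|\mu^*\|=a$ and $W\mu^*\le\liminf_i W_{\delta_i}\mu^{(\delta_i)}$ pointwise. By (3.3), Lemma 4 and Fatou's lemma, $c\mu^*$ is admissible. So $\operatorname{Cap}_g(K)\ge ca$, which is false if $L=1/c$.

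We can therefore fix $\delta$ such that $\mu=\mu^{(\delta)}$ satisfies $V^\delta_\mu\ge2$ on $K$. Let $\nu=C_*\mu_\delta$, with $C_*$ a large constant.

Suppose $R=R_{t_k/2}(x)>\delta$. By (2.2), $W_\delta\mu\ge2^{-d-1}t_k$ on $B(x,R)$. By (F2) and (2.3), $v>t_k$ on that ball if $C_*$ is large enough. Thus $\rho_k(x)\ge R$, and (3.1) gives the first part of (3.2).

Since $v\le CW_\delta\mu$, we have $O_{k+l}\subset\{W_\delta\mu>L_1t_k\}$ for a fixed $l$. Lemma 4(a) and (3.3) give the second part. ∎

## 4. The estimate on one scale

**Proposition 6.** *There are $r_0,\varepsilon_0>0$ and numbers $M_r>t_0$ $(0<r\le r_0)$, depending only on the data, with $M_r\le M_{r/2}\le CM_r$ and $M_r\to\infty$ as $r\to0$, such that the following holds. Let $K$ be compact with $\operatorname{Cap}_g(K)\le\varepsilon_0r^{N-p}$, and let $u$ be a subsolution of (1.1) in $B_{4r}\setminus K$. Then*
$$\operatorname{cap}\big((K\cup\{u\ge M_r\})\cap\overline B_r\big)\le C\,M_r^{1-p}\operatorname{Cap}_g(K).$$
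*The balls have an arbitrary common centre.*

*Proof.* **Step 1: choice of constants.** Fix $p-1<\gamma<q_1<q$ with $\theta_1:=\gamma/q_1\ge1/2$. Put
$$m=\frac p{1-\theta_1},\qquad\theta=\frac1{2N},\qquad\sigma=\frac{p-1}{1-\theta},\qquad n=2Nl,\qquad\Lambda=2^n.$$
Thus $m-p=\theta_1m$, and $\sigma$ is allowed in (F3).

By (G2), $g_{i+1}/g_i\le C_0(g_{k+n}/g_k)^{1/n}$ for $i<k$. Multiplying $l$ of these inequalities gives
$$g_k\,(g_k/g_{k+n})^\theta\le Cg_{k-l}\qquad(k\ge l).\tag{4.1}$$

Let $k_0$ be the least $k$ with $h_kr^p\ge1$, and put $T=T(r)=t_{k_0}$. Choose $r_0$ so small that $k_0\ge l$. By (2.1), $T(r)\le T(r/2)\le CT(r)$, and $T(r)\to\infty$ as $r\to0$. By (G1),
$$g(t)\ge r^{-p}T^{p-1}(t/T)^q\qquad(t\ge T).\tag{4.2}$$

Let $\varepsilon_1\le1$ be a small constant, and put $\varepsilon_0=\varepsilon_1/(2L)$. Take any $a$ with $L\operatorname{Cap}_g(K)<a\le\varepsilon_1r^{N-p}$. Let $v,O_k,\rho_k$ be given by Lemma 5. The sets $O_k$ are bounded and open, and only finitely many are nonempty.

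By (2.4), $\rho_k\le C|O_0|^{1/N}\le C\varepsilon_1^{1/(N-p)}r$. By (2.1), $\sum_{k<k_0}h_k\le Cr^{-p}$. So for small $\varepsilon_1$,
$$\sum_{k\ge k_0}h_k\rho_k^p>1\ \text{ on }K.\tag{4.3}$$
In particular $K\subset\{v>T\}$.

We need three gradient bounds:
$$\int_{\{v<T\}}|\nabla v|^p\le CTa,\qquad\int_{B_{3r}}|\nabla v|^{p-1}\le Cra,\qquad\int_{O_k}\Big(\frac{\rho_k|\nabla v|}{t_k}\Big)^\sigma\le C|O_k|.\tag{4.4}$$
The first follows by testing the equation for $v$ with $\min(v,T)$. The second follows from (F3), since $\inf_{B_{3r}}v^{p-1}\le Car^{p-N}$ by (2.4).

For the third, Vitali's lemma gives disjoint balls $B^i=B(x_i,\rho_k(x_i))\subset O_k$ such that the balls $5B^i$ cover $O_k$. On $5B^i$ we have $\rho_k\le6\rho_k(x_i)$ and $\inf v\le t_k$. Apply (F3) on each $5B^i$ and sum.

**Step 2: the energy inequality.** Let $\ell\ge1$ and $r\le s<s'\le3r$. Put
$$\Gamma=\frac{3r}{s'-s},\qquad z=(u-\Lambda v-\ell T)_+,\qquad D=\{z>0\}\subset B_{4r}\setminus K.$$
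Let the index $i$ range over the integers $k\ge k_0$ and one extra symbol $*$. Define
$$\chi_k=h_k^{1/p}\rho_k,\quad\lambda_k=t_k,\qquad\chi_*=\frac{\operatorname{dist}(\cdot,B_s)}{s'-s},\quad\lambda_*=T,$$
$$\eta=\Big(1-\sum_i\chi_i^p\Big)_+,\qquad S=\sum_i\chi_i^{p-1}|\nabla\chi_i|.$$
The function $\eta$ is Lipschitz, and $|\nabla\eta|\le pS$. By (4.3), its support is a compact subset of $\overline B_{s'}\setminus K$. It equals $1$ on $B_s\cap\{v\le T\}$.

On $D$, put $P=A(x,\nabla u)-A(x,\Lambda\nabla v)$ and $Q=P\cdot\nabla z\ge0$. If $|\nabla u|$ exceeds a large multiple of $\Lambda|\nabla v|$, then $Q\ge\frac\alpha2|\nabla u|^p$. Hence, in all cases,
$$|P|\le CQ^{1/p'}+C|\nabla v|^{p-1},\qquad|\nabla z|^p\le CQ+C|\nabla v|^p.\tag{4.5}$$

Consider the finite quantities
$$X=\int_Dg(u)\eta^m,\qquad Y=\int_D|P|\,S\,\eta^{m-1}.$$
We claim that
$$X+Y\le C\Gamma^m\big(a+r^{-p}T^{p-1}|D\cap B_{s'}|\big).\tag{4.6}$$

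Since $-\mathcal L(\Lambda v)\ge0$, we have
$$\int_D P\cdot\nabla\varphi+\int_D g(u)\varphi\le0$$
for every $0\le\varphi\in W^{1,p}$ that has compact support in $B_{4r}\setminus K$ and vanishes off $D$. Note that $g(u)>0$ on $D$.

First take $\varphi=\min(z/t,1)\eta^m$ with $t>0$. This gives the first inequality below, and letting $t\to0$ gives the second:
$$\int_{\{0<z<t\}}Q\eta^m\le mp\,t\,Y,\qquad X\le mpY.\tag{4.7}$$

Next, as in [KM], let $\psi_i(t)=1-(1+t/\lambda_i)^{1-\gamma/(p-1)}$. Then $0\le\psi_i\le1$ and $\psi_i'(t)^{1-p}=C\lambda_i^{p-1}(1+t/\lambda_i)^\gamma$. Take $\varphi=\sum_i\psi_i(z)\chi_i^p\eta^m$. Since $\sum_i\chi_i^p\le1$ where $\eta>0$, we get
$$Z:=\sum_i\int_DQ\,\psi_i'(z)\chi_i^p\eta^m\le(m+1)pY.$$
By (4.5) and Young's inequality, for any $\epsilon>0$,
$$Y\le\epsilon Z+C_\epsilon\sum_i\int_D|\nabla\chi_i|^p\psi_i'(z)^{1-p}\eta^{m-p}+C\int_D|\nabla v|^{p-1}S\eta^{m-1}.$$
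Fix $\epsilon$ so that $\epsilon Z\le Y/2$.

We have $|\nabla\chi_k|^p\le h_k1_{O_k}$ almost everywhere. Also $t_k+z\le u$ on $D\cap O_k$, and $T+z\le u$ on $D$. Therefore
$$Y\le C\Big(I_*+J_*+\sum_{k\ge k_0}(I_k+J_k)\Big),\tag{4.8}$$
where
$$I_*=\Gamma^pr^{-p}T^{p-1}\int_D\Big(\frac uT\Big)^\gamma\eta^{m-p},\qquad J_*=\frac\Gamma r\int_{B_{3r}}|\nabla v|^{p-1},$$
$$I_k=g_k\int_{D\cap O_k}\Big(\frac u{t_k}\Big)^\gamma\eta^{m-p},\qquad J_k=g_k\int_{D\cap O_k}\Big(\frac{\rho_k|\nabla v|}{t_k}\Big)^{p-1}\eta^{m-1}.$$

By (4.4), $J_*\le C\Gamma a$. Next, $(u/T)^\gamma\eta^{m-p}=((u/T)^{q_1}\eta^m)^{\theta_1}$. So Young's inequality and (4.2) give, for any new $\epsilon>0$,
$$I_*\le\epsilon X+C_\epsilon\Gamma^mr^{-p}T^{p-1}|D\cap B_{s'}|.$$

On $D\cap O_k$ we have $u>\Lambda t_k=t_{k+n}$. Put
$$\Xi_k=g_{k+n}(u/t_{k+n})^{q_1}\eta^m1_{D\cap O_k}.$$
By (G1), $\Xi_k\le g(u)\eta^m(t_{k+n}/u)^{q-q_1}1_{D\cap O_k}$. Summing a geometric series gives $\sum_k\int\Xi_k\le CX$.

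The integrands of $I_k$ and $J_k$, including the factor $g_k$, are at most
$$\Lambda^\gamma g_k\,g_{k+n}^{-\theta_1}\,\Xi_k^{\theta_1}\qquad\text{and}\qquad g_k\,g_{k+n}^{-\theta}\,\Xi_k^\theta\,\Big(\frac{\rho_k|\nabla v|}{t_k}\Big)^{p-1}$$
respectively. For the second bound we used $m-1\ge\theta m$. Apply Young's inequality to each. Since $g_k\le g_{k+n}$, and both $\theta_1/(1-\theta_1)$ and $\theta/(1-\theta)$ exceed $\theta$, we obtain
$$I_k+J_k\le\epsilon\int\Xi_k+C_\epsilon\,g_k\Big(\frac{g_k}{g_{k+n}}\Big)^\theta\int_{O_k}\Big[1+\Big(\frac{\rho_k|\nabla v|}{t_k}\Big)^\sigma\Big].$$
By (4.1) and (4.4), the last term is at most $C_\epsilon g_{k-l}|O_k|$. So (3.2) gives
$$\sum_{k\ge k_0}(I_k+J_k)\le C\epsilon X+C_\epsilon a.$$
Insert these bounds in (4.8), use $X\le mpY$, and take $\epsilon$ small. This proves (4.6).

**Step 3: a capacity inequality.** Define
$$E(\ell,s)=B_s\cap\big(\{v>T\}\cup\{u>\Lambda v+\ell T\}\big),\qquad e(\ell,s)=\frac{|E(\ell,s)|}{r^N},\qquad\bar a=\frac a{T^{p-1}r^{N-p}}\le\varepsilon_1 .$$
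The sets $E(\ell,s)$ are open. We claim that, for $0<\tau\le1$,
$$\operatorname{cap}E(\ell+\tau,s)\le C\tau^{-p}\,\Gamma^m\,r^{N-p}\big(\bar a+e(\ell,s')\big).\tag{4.9}$$

Let $s''=(s+s')/2$, and apply Step 2 with the radii $s''<s'$. On $B_{s''}$, put
$$\varphi=\min\Big\{1,\ \frac z{\tau T}+\frac vT\Big\},$$
with $\varphi=1$ on $K$. Then $\varphi=1$ on the neighbourhood $\{v>T\}$ of $K$, so $\varphi\in W^{1,p}(B_{s''})$. Also $\varphi=1$ on $E(\ell+\tau,s)$.

Where $\varphi<1$, we have $v<T$, $z<\tau T$ and $\eta=1$. So (4.4), (4.5) and (4.7) give
$$\int_{B_{s''}}|\nabla\varphi|^p\le C\tau^{-p}T^{1-p}(Y+a).$$
The inequalities of Hölder and Sobolev, together with (4.4), give
$$\int_{B_{s''}}\varphi^p\le|D\cap B_{s'}|+\int_{B_{3r}}\min(1,v/T)^p\le Cr^N\big(e(\ell,s')+\bar a\big).$$
Multiply $\varphi$ by a cutoff between $B_s$ and $B_{s''}$, and use (4.6). This proves (4.9).

**Step 4: De Giorgi iteration.** Take $\ell=1$, $s=2r$, $s'=3r$ in (4.6). This gives $X\le Cr^{N-p}T^{p-1}$. Then (4.2) and (2.4) show that, for every $\ell_0\ge1$,
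$$e(\ell_0,2r)\le C\ell_0^{-q}+C\varepsilon_1^\kappa.\tag{4.10}$$

Put $e_j=e\big(\ell_0+1-2^{-j},\,(3+2^{-j})r/2\big)$. By (4.9) and Sobolev's inequality,
$$e_{j+1}\le C^{j+1}(\bar a+e_j)^\kappa,$$
where $C$ does not depend on $\ell_0$ or $\varepsilon_1$. Since $\kappa>1$, a nonnegative sequence with $x_{j+1}\le C^{j+1}(2x_j)^\kappa$ tends to $0$ if $x_0$ is below a fixed threshold. Use (4.10) to fix $\ell_0$ and $\varepsilon_1$ so that $e_0$ is below this threshold.

As $\bar a>0$, it is then impossible that $e_j>\bar a$ for all $j$. Hence $e(\ell_0+1,3r/2)\le\bar a$. One more application of (4.9) gives
$$\operatorname{cap}E(\ell_0+2,5r/4)\le Cr^{N-p}\bar a=CT^{1-p}a.$$
With $M_r=(\Lambda+\ell_0+3)T(r)$, this set contains $(K\cup\{u\ge M_r\})\cap\overline B_r$. Finally, let $a\downarrow L\operatorname{Cap}_g(K)$. ∎

## 5. Proof of Theorem 1

### The maximal solution

With $K=\emptyset$, Proposition 6 gives the Keller–Osserman bound: a subsolution in $B_{4r}$ is at most $M_r$ in $B_r$.

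Exhaust $\Omega$ by smooth open sets $\Omega_i\Subset\Omega_{i+1}$. The solutions in $\Omega_i$ with boundary value $j$ increase, as $j\to\infty$, to a large solution $U_i$ in $\Omega_i$. By comparison, $U_i$ decreases in $i$ and dominates every solution in $\Omega$. In particular, it dominates the bounded solution with zero boundary values on a ball containing $\overline\Omega$. So $U=\lim U_i$ is the maximal solution, and it is bounded below.

From now on $x_0=0$, $F=\mathbb R^N\setminus\Omega$ and $r_j=2^{-j}$ for $j\geq1$.

### Necessity of (1.2)

Suppose the integral in (1.2) converges. Put
$$a_j=\operatorname{Cap}_g(F\cap\overline B_{4r_j})+r_j^N,\qquad b_j=(a_jr_j^{p-N})^{1/(p-1)}.$$
Then $\sum b_j<\infty$. So, for all $j$ from some $j_0$ on, Proposition 6 applies to $U$ with $r=r_j$ and $K=F\cap\overline B_{4r_j}$. Write $M_j=M_{r_j}$.

Fix $J>j_0$. Let $S_j=\{r_{j+1}\le|x|\le r_j\}$ for $j_0\le j<J$, and let $S_J=\overline B_{r_J}$. Choose a compact neighbourhood $H_j$ of the compact set $(F\cup\{U\ge M_j\})\cap S_j$ such that
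$$\operatorname{cap}H_j\le CM_j^{1-p}a_j,\qquad H_j\subset\{|x|>r_{j+2}\}\ \text{ if }j<J.$$
Let $\nu_j$ be $M_{j+1}^{p-1}$ times the capacitary measure of $H_j$. Then $\|\nu_j\|\le Ca_j$. The potential $v$ of $\nu=\sum_{j=j_0}^J\nu_j$ satisfies $v\ge M_{j+1}$ in the interior of $H_j$.

Choose a continuous radial function $\omega$ on $\overline B_{r_{j_0}}$ with $M_j\le\omega\le M_{j+1}$ on $S_j$ and $\omega=M_{j_0}$ on $\partial B_{r_{j_0}}$. Let
$$G=\{x\in\Omega\cap B_{r_{j_0}}:U(x)<\omega(x)\}.$$
In $G$, the function $\max(U,t_0)$ is $A$-subharmonic and at most $\omega$.

Let $\xi\in\partial G\cap S_j$ with $|\xi|<r_{j_0}$. Then $\xi\in F$ or $U(\xi)\ge M_j$. So $\xi$ is an interior point of $H_j$, and $v(\xi)\ge\omega(\xi)$. The comparison principle for sub- and superharmonic functions [HKM, Chapter 7] now gives
$$U\le v+M_{j_0}\quad\text{in }G.\tag{5.1}$$

For $x\in B_{r_J}$ and $s\ge r_J$,
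$$\Big(\frac{\nu(B(x,s))}{s^{N-p}}\Big)^{\frac1{p-1}}\le C\Big(\sum_{r_j\le8s}b_j^{p-1}\Big(\frac{r_j}s\Big)^{N-p}\Big)^{\frac1{p-1}}\le C\sup_{r_j\le8s}b_j\Big(\frac{r_j}s\Big)^{d/2}.$$
Bound the supremum by the sum and integrate in $s$. This gives $W_{r_J}\nu(x)\le C\sum_jb_j$.

The remaining part of $W\nu(x)$ is at most $W\nu'(x)$, where $\nu'$ is the restriction of $\nu$ to $B_{2r_J}$. We have $\|\nu'\|\le Cr_J^{N-p}\sup_jb_j^{p-1}$. By (2.4) and (F2), there is therefore a point $x_J\in B_{r_J}$ with
$$v(x_J)\le C\sum_jb_j.$$
This bound does not depend on $J$. For large $J$ it is less than $M_{J+1}$, so $x_J$ is not an interior point of $H_J$. Hence $x_J\in\Omega$ and $U(x_J)<M_J$, which means that $x_J\in G$. By (5.1), $U(x_J)$ stays bounded while $x_J\to0$.

### Sufficiency of (1.2)

Put $\underline U(r)=\inf_{\Omega\cap B_r}U$, and suppose that $U$ does not tend to $\infty$ at $0$. Then $|\underline U(r)|\le M$ for all $r$ and some $M\ge t_0$. In this subsection, constants may depend on $M$. We prove the one-layer estimate
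$$\underline U(4r)-\underline U(8r)\ge c\,\min\Big\{1,\frac{\operatorname{Cap}_g(F\cap\overline B_r)}{r^{N-p}}\Big\}^{\frac1{p-1}}-Cr^{p'}\qquad(0<r\le1).\tag{5.2}$$
Summing (5.2) over $r=r_j$ shows that the integral in (1.2) converges, which finishes the proof. As in [L] and [NV], we build a subsolution from a measure on $F$.

Let $\mu$ be admissible and supported in $F\cap\overline B_r$, with $\|\mu\|\le r^{N-p}$. Fix $i$ and $0<\delta<\min\{r/2,\operatorname{dist}(\Omega_i,F)\}$. Let $y\in W^{1,p}_0(B_{8r})$ solve
$$-\mathcal Ly+g_+\big(\underline U(8r)+y\big)=\varepsilon^{p-1}\mu_\delta,\tag{5.3}$$
where $g_+=\max(g,0)$ and $\varepsilon$ is a small constant. Then $\underline U(8r)+y$ is a subsolution of (1.1) in $\Omega_i\cap B_{8r}$. By comparison,
$$U_i\ge\underline U(8r)+y\quad\text{in }\Omega_i\cap B_{8r}.\tag{5.4}$$

By comparison, (F2) and (2.3), we have $y\le C_1\varepsilon W\mu$. Therefore
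$$g_+\big(\underline U(8r)+y\big)\le g(2M)+\tilde g(2C_1\varepsilon W\mu).$$
Fix $\varepsilon$ with $2C_1\varepsilon\le1$ and $(2C_1\varepsilon)^q\le\varepsilon^{p-1}/2$. By (2.1) and admissibility,
$$\int_{B_{8r}}g_+\big(\underline U(8r)+y\big)\le Cr^N+\tfrac12\varepsilon^{p-1}\|\mu\|.$$
Test (5.3) with a cutoff between $B_{2r}$ and $B_{4r}$. This gives
$$c\|\mu\|\le Cr^N+\frac Cr\int_{B_{4r}\setminus B_{2r}}|\nabla y|^{p-1}.\tag{5.5}$$

Outside $B_{2r}$ we have $W\mu\le C$, so $y<C_2$ there for some constant $C_2>0$. The truncation $\bar y=\min(y,C_2)$ satisfies $-\mathcal L\bar y\ge-g(M+C_2)$ in $B_{8r}$. By the first part of (F3), $\bar y+Cr^{p'}\ge0$. Apply the second part of (F3) to this function, with $\sigma=p-1$, and use (5.5):
$$c\|\mu\|\le r^{N-p}\Big(\inf_{B_{4r}}\bar y+Cr^{p'}\Big)^{p-1}.$$
Thus $y\ge c(\|\mu\|r^{p-N})^{1/(p-1)}-Cr^{p'}$ on $B_{4r}$, with constants independent of $i$ and $\delta$. Insert this in (5.4), let $i\to\infty$, and take the supremum over $\mu$. This proves (5.2). ∎

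**Remark 7.** The measure $cr^{-p}1_{F\cap B_r}dx$ has Wolff potential at most $t_0$, so it is admissible. Hence (1.2) holds at every boundary point where $F$ has positive lower Lebesgue density.

## 6. Proof of Theorem 2

Suppose $\operatorname{Cap}_g(K)=0$, and let $u$ be a solution in $G\setminus K$. Apply Proposition 6 on small balls centred on $K$. It shows that $\operatorname{cap}K=0$ and, by continuity of $u$, that $u$ is bounded above near $K$. If $g$ is odd, the same applies to $-u$. So in either case $u$ is bounded near $K$.

Choose smooth $0\le\varphi_j\le1$, equal to $1$ near $K$, with $\varphi_j\to0$ in $D^{1,p}$. Let $0\le\zeta\in C_c^\infty(G)$. Testing with $u\zeta^p(1-\varphi_j)^p$ shows that $u\zeta(1-\varphi_j)$ is bounded in $W^{1,p}$. Hence $u\in W^{1,p}_{loc}(G)$. Testing with $\zeta(1-\varphi_j)$ shows that $u$ solves (1.1) weakly in $G$. Being locally bounded, it has a continuous representative.

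Conversely, suppose $\operatorname{Cap}_g(K)>0$, and let $B$ be an open ball containing $K$.

*Case $|K|>0$.* Then $K$ has positive lower density at some point of $\partial K$. If $K$ has no interior, take a density point. Otherwise, take a point where a ball contained in $K$ touches $\partial K$. By Remark 7 and Theorem 1, the maximal solution in $B\setminus K$ blows up at that point. So $K$ is not removable.

*Case $|K|=0$.* Take an admissible $\mu\ne0$ on $K$. Let $y_\delta\in W_0^{1,p}(B)$ solve
$$-\mathcal Ly_\delta+g(y_\delta)=\varepsilon^{p-1}\mu_\delta,$$
with $\varepsilon$ as in Section 5. By comparison, $-C_B\le y_\delta\le t_0+C_1\varepsilon W\mu$. Hence $|g(y_\delta)|\le C_B'+\tilde g(W\mu)\in L^1(B)$.

Along a sequence $\delta\to0$, the functions $y_\delta$ converge in $B\setminus K$ to a solution $y\ge-C_B$. Let $\zeta\in C_c^\infty(B)$ equal $1$ near $K$. By (F1) and dominated convergence,
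$$\int A(x,\nabla y)\cdot\nabla\zeta+\int g(y)\zeta=\varepsilon^{p-1}\|\mu\|>0.$$
Since $|K|=0$, no extension of $y$ solves (1.1) in $B$. ∎

## 7. Proof of Theorem 3, and an example

Let $K\subset\overline B_1$. As noted in Section 2, admissible measures on $K$ have mass at most $C$.

**(a)** Put $W^1\mu=W\mu-W_1\mu$, and let $G_p$ be the Bessel kernel of order $p$. By [BNV, Theorem 2.3],
$$\int(W^1\mu)^q\asymp\int(G_p*\mu)^{q/(p-1)}.$$
The exponent $q/(p-1)$ is conjugate to $\hat q$. By [AH, Chapter 2],
$$C_{p,\hat q}(K)=\sup_{\operatorname{supp}\mu\subset K}\Big(\frac{\|\mu\|}{\|G_p*\mu\|_{q/(p-1)}}\Big)^{\hat q},$$
and some $\mu_K$ on $K$ satisfies $\|\mu_K\|=\int(G_p*\mu_K)^{q/(p-1)}=C_{p,\hat q}(K)$.

If $\mu$ is admissible, then (2.4) gives
$$\int(W^1\mu)^q\le\int_{\{W\mu>1\}}(W\mu)^q+\int_{B_2}(W\mu)^{p-1}\le C\|\mu\|.$$
Hence $C_{p,\hat q}(K)\ge c\|\mu\|$.

Conversely, $W_1\mu_K\le C$. So for small $\theta$, we have $W\mu_K\le2W^1\mu_K$ on $\{\theta W\mu_K>1\}$. Thus
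$$\int\tilde g(\theta W\mu_K)\le C\theta^q\|\mu_K\|\le\theta^{p-1}\|\mu_K\|,$$
and $\theta^{p-1}\mu_K$ is admissible.

For compact sets of larger diameter, the same proof works with constants depending on the diameter. So the two capacities have the same compact null sets.

**(b)** Let $\mu$ be admissible. By (2.2), $W\mu\ge2^{-d}W_\rho\mu(x)$ on $B(x,\rho)$. Hence $\rho^N\tilde g(2^{-d}W_\rho\mu(x))\le C$. This gives $W_\rho\mu\le C\log(e/\rho)$ for $\rho\le1$, so a fixed multiple of $\mu$ satisfies the stated constraint.

Conversely, suppose $W_\rho\mu\le\log(e/\rho)$ for $0<\rho\le1$. Then $R_t\le e^{1-t}$ for $t>1$, and $R_{t_0/2}\le C$ because $\|\mu\|\le C$. Since $h_k\le e^{t_k}$, the sum $\sum_kh_kR_{t_k}^p$ is bounded by a constant. The proof of Lemma 4(a), with $\delta\to0$, gives
$$\sum_kg_k|\{W\mu>L_1t_k\}|\le C\int\sum_kh_kR_{t_k}^p\,d\mu\le C\|\mu\|.$$
By Lemma 4(b), $c\mu$ is admissible. ∎

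**Example.** Let $g(t)=e^t-1$. The uniform measure of mass $c\rho^{N-p}\log^{p-1}(e/\rho)$ on a ball of radius $\rho\le1$ satisfies the constraint in Theorem 3(b). Let $\mathbf e$ be a unit vector, put $\varrho_j=2^{-j}j^{-2/d}$, and for large $j_1$ set
$$\Omega=B_1\setminus\Big(\{0\}\cup\bigcup_{j\ge j_1}\overline B(2^{-j}\mathbf e,\varrho_j)\Big).$$
At the origin, the integral (1.2) is at least
$$c\sum_{j\ge j_1} j\,(2^j\varrho_j)^d=c\sum_{j\ge j_1}\frac1j=\infty.$$
Remark 7 applies at all other boundary points. So $\Delta_pu=e^u-1$ has a large solution in $\Omega$.

On the other hand, the Wiener integral at the origin formed with the $(N-p)$-dimensional Hausdorff content is at most $C\sum_jj^{-2}<\infty$. So the sufficient condition of [NV] is not necessary.
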